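\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\mm{\overline{\mathcal{M}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Siegel modular forms and the slope six]{\bf Siegel modular forms,
singularities of theta divisors, and the slope six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

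\section{Introduction}

This paper studies how small the slope of a Siegel modular form can be if the
form is required not to vanish at a given abelian variety. We show that slope
$6+o(1)$ can be reached at every simple principally polarized abelian variety
of dimension $g$ whose theta divisor has multiplicities $o(g)$. This includes
the Jacobian of a general curve, and curves on $K3$ surfaces show that the
constant $6$ is optimal. It follows that in large genus there are enough
pluricanonical forms on $\mm_g$ coming from Siegel modular forms to define a
birational map. We work over $\CC$ and assume $g\geq 3$.

Let $F\neq 0$ be a cusp form of weight $k$ for $\Sp(2g,\ZZ)$, and let $b$ be
its order of vanishing in the variable $q=\exp(2\pi i\tau_{gg})$. The
\emph{slope} of $F$ is $k/b$. For a principally polarized abelian variety
$(A,\Theta)$ we put
$$s(A):=\inf\{\text{slope of }F:\ F\text{ is a cusp form which does not
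vanish at }[A]\in \cA_g\}.$$
The condition $s(A)<c$ is Zariski open. Under the Torelli map $F$ becomes a
section of $k\lambda-b\delta_0$ on $\mm_g$, so lower bounds for slopes of
divisors on $\mm_g$ force modular forms to vanish on all Jacobians. This
approach to the Schottky problem was one motivation for the Slope Conjecture
of Harris and Morrison \cite{HMo}, which proposed the bound $6+12/(g+1)$.
Farkas and Popa \cite{FP} disproved the conjecture, and showed that a divisor
violating it contains the $K3$ locus. Recently Bakker and Grushevsky \cite{BG}
proved that the slope of $\mm_g$ has order $(\log g)^{-2}$.

These results give no upper bound for $s(JC)$, because an extension of a
section from $\cM_g$ to $\cA_g$ need not keep its order of vanishing at the
boundary. Siegel forms of small slope do exist, but the known ones vanish on
Jacobians. This is the case for the Andreotti--Mayer form, whose slope tends
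to $6$ (cf.\ \cite{M}), and for the forms of slope $O(1/g)$ obtained by Tai's
dimension count (cf.\ \cite{T}, \cite{BG}). As far as we know, the best bound
available for a general curve of large genus was $s(JC)\leq 8+2^{3-g}$, given
by the product of the even theta constants. Our main result is the following.

\begin{theorem}\label{simple}
Let $(A,\Theta)$ be a simple principally polarized abelian variety of
dimension $g$, and let $\mu$ be the largest multiplicity of a point of
$\Theta$. Then
$$s(A)\leq 6+24\,\frac{\mu}{g}\Bigl(1+\log\frac{g}{\mu}\Bigr).$$
\end{theorem}

Thus if all cusp forms of slope less than $6+\epsilon$ vanish at $A$, then
either $A$ is not simple, or $\Theta$ has a point of multiplicity at least
$c(\epsilon)g$, with $c(\epsilon)>0$ independent of $g$. Both alternatives are
needed (cf.\ Remark \ref{needed}). For Jacobians the error term can be
improved, and there is a matching lower bound.

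\begin{theorem}\label{jac}
(a) If $C$ is a Brill--Noether--Petri general curve of genus $g$ with simple
Jacobian, then $s(JC)<6+34/\sqrt g$. In particular, some cusp form of slope
less than $6+34/\sqrt g$ does not vanish identically on the Jacobian locus.

\noindent
(b) If $C$ is a very general hyperplane section of a $K3$ surface whose Picard
group is generated by the hyperplane class, then
$$6+\frac{12}{g+1}\leq s(JC)<6+\frac{34}{\sqrt g}.$$
\end{theorem}

The passage from $8$ to $6$ crosses the slope $13/2$ of the canonical class of
$\mm_g$. We obtain:

\begin{corollary}\label{pluri}
For $g\geq 18500$ there is an $m>0$ such that the $m$-canonical forms on a
desingularization of $\mm_g$ which are restrictions of Siegel modular forms
define a birational map.
\end{corollary}

That $\mm_g$ is of general type in this range is of course due to Harris,
Mumford and Eisenbud (cf.\ \cite{HMu}, \cite{EH}). The point of the corollary
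is that the forms can be found on $\cA_g$.

Both theorems come from an inequality valid for every $(A,\Theta)$. For a
power series $f(u)$ in $g$ variables and a vector $w$ of positive weights, let
$\ord_w f$ be the least value of $w\cdot\beta$ over the monomials $u^\beta$
occurring in $f$, and put $|w|=\sum w_l$. If $\theta$ is the theta function of
$A=\CC^g/\Lambda$, the \emph{Newton distance} of $\Theta$ at $x\in A$ is
$$\alpha(x):=\sup\Bigl\{\frac{\ord_w\theta(x+hu)}{|w|}:\
h\in \GL_g(\CC),\ w\in\ZZ_{>0}^g\Bigr\}.$$
Only linear changes of coordinates are allowed here. Since $(A,\Theta)$ is log
canonical (cf.\ \cite{Ko}, Theorem 17.13), we always have $\alpha(x)\leq 1$,
and hence $\mu\leq g$. For $0\leq j\leq g$ we set
$$\alpha_j(A):=\sup_Z\ \inf_{x\in Z}\alpha(x),$$
where $Z$ runs over the irreducible subvarieties of $A$ of dimension $j$.

\begin{theorem}\label{newton}
For every principally polarized abelian variety of dimension $g$ we have
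$$s(A)\leq 6+\frac{12}{g+1}\sum_{j=0}^g\alpha_j(A).$$
\end{theorem}

The forms we construct are essentially resultants of $g+1$ differential
polynomials in $\theta$. Each factor $\theta$ contributes $1/2$ to the weight
and $1/12$ to the order of vanishing, while each derivative adds only $1/g$ to
the weight. We estimate the resultants in \S2, and in \S3 we use invariant
theory to find differential polynomials without common zeros. In \S4 we bound
the Newton distance by means of the Gauss map. Jacobians are treated in \S5,
and \S6 contains the applications.

Several ingredients have precedents. The number $1/12$ occurs in Mumford's
computation of the Andreotti--Mayer class \cite{M} and in the height formula of
de Jong and Shokrieh \cite{dJS}. Producing sections from invariants which do
not vanish at one fibre is the method of Cornalba and Harris \cite{CH}.
Covariant differential operators were applied to slopes of Siegel forms in
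\cite{GIMS}, and the operators built from roots of unity which we use are the
multilinear Hirota operators of \cite{GRH}. The argument of \S4 is related to
the differentiation in a family of points used by Ein, K\"uchle and Lazarsfeld
\cite{EKL}.

We do not determine $s(JC)$ for the general curve. Our upper bound applies to
$K3$ sections as well, so the method cannot go below $6+12/(g+1)$.

\begin{question}
For large $g$, is there a cusp form of slope less than $6$ which does not
vanish on the Jacobian locus?
\end{question}

\section{Determinants of Jacobi forms}

The goal of this section is to turn $g+1$ Jacobi forms without a common zero
on $A$ into a Siegel modular form not vanishing at $A$. We first fix notation.
For $\tau$ in the Siegel space $\HH_g$ put $A_\tau=\CC^g/(\ZZ^g+\tau\ZZ^g)$.
For a characteristic $m=(m',m'')\in\{0,\frac12\}^{2g}$ let
$$\theta[m](\tau,z)=\sum_{r\in\ZZ^g+m'}
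\exp\bigl(\pi i\,r^T\tau r+2\pi i\,r^T(z+m'')\bigr),
\qquad \theta:=\theta[0].$$
For even $n>0$ we identify $R_n(\tau):=H^0(A_\tau,n\Theta)$ with the space of
entire functions having the same factors of automorphy as $\theta^n$. It has
the basis
$$\vartheta_{n,\sigma}(\tau,z)=\sum_{r\equiv\sigma\bmod n}
\exp\Bigl(\frac{\pi i}{n}\,r^T\tau r+2\pi i\,r^Tz\Bigr),
\qquad \sigma\in(\ZZ/n)^g .$$

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)
\in\Sp(2g,\ZZ)$ write $J=c\tau+d$ and $S=J^{-1}c$. The matrix $S$ is
symmetric. The transformation formulas (cf.\ \cite{I}, Chapters II and V) read
\begin{equation}\label{tr1}
\theta(\gamma\tau,J^{-T}z)=\epsilon_\gamma\,(\det J)^{1/2}
\exp(\pi i\,z^TSz)\,\theta[m_\gamma](\tau,z),
\end{equation}
\begin{equation}\label{tr2}
\vartheta_{n,\sigma}(\gamma\tau,J^{-T}z)=(\det J)^{1/2}\exp(\pi i n\,z^TSz)
\sum_{\sigma'}U_{\sigma\sigma'}(\gamma)\,\vartheta_{n,\sigma'}(\tau,z).
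\end{equation}
Here $\epsilon_\gamma^8=1$, the characteristic $m_\gamma$ depends only on
$\gamma$, and $U(\gamma)$ is a constant invertible matrix. On a subgroup of
finite index $U(\gamma)$ is an eighth root of unity times the identity.

For $k\in\ZZ$ the group $\Sp(2g,\ZZ)$ acts on functions on $\HH_g\times\CC^g$
by
$$(f|\gamma)(\tau,z)=(\det J)^{-k}\exp(-\pi i n\,z^TSz)\,
f(\gamma\tau,J^{-T}z).$$
By a \emph{Jacobi form} of weight $k$ and even index $n>0$ we mean a
holomorphic function with finite orbit under this action, such that
$f(\tau,\cdot)\in R_n(\tau)$ for all $\tau$. Each $f|\gamma$ then has a Fourier
expansion in monomials $q^\nu\zeta^r$, where $\zeta=\exp(2\pi iz_g)$, the
exponents $\nu$ are rational with bounded denominator, and the coefficients
depend on the remaining variables.

Let $\phi_\gamma:\RR\to\RR$ be the convex piecewise linear function which
interpolates $x^2/2$ at the points of $\ZZ+(m'_\gamma)_g$. If $y$ is the
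fractional part of $x-(m'_\gamma)_g$, then
\begin{equation}\label{phi}
\phi_\gamma(x)-\frac{x^2}{2}=\frac{y(1-y)}{2}\leq\frac18 .
\end{equation}
We say that $f$ has \emph{defect at most $e$} if, for every $\gamma$, all the
monomials $q^\nu\zeta^r$ occurring in $f|\gamma$ satisfy
$$\nu\geq n\,\phi_\gamma(r/n)-e.$$
Weights and indices add under multiplication. By the convexity of
$\phi_\gamma$, so do bounds on the defect.

From now on we fix $\tau_0\in\HH_g$ and write $A=A_{\tau_0}$.

\begin{lemma}\label{lift}
Every element of $R_n(\tau_0)$ is the restriction of a Jacobi form of weight
$1$, index $n$ and defect at most $n/8$.
\end{lemma}

\begin{proof}
Since $|2\Theta|$ is base point free, $\vartheta_{2,\sigma'}(\tau_0,0)\neq 0$
for some $\sigma'$. Hence the products
$\vartheta_{2,\sigma'}(\tau,0)\,\vartheta_{n,\sigma}(\tau,z)$ span
$R_n(\tau_0)$. By (\ref{tr2}) they are Jacobi forms of weight $1$, and their
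span is stable under $\Sp(2g,\ZZ)$. All their monomials satisfy
$\nu\geq r^2/2n$, so (\ref{phi}) gives the bound on the defect.
\end{proof}

\begin{lemma}\label{det}
Let $f_1,\ldots,f_N$, where $N=n^g$, be Jacobi forms of index $n$ which
restrict to a basis of $R_n(\tau_0)$. Suppose that $f_l$ has weight $k_l$ and
defect at most $e_l$, and put
$$K=\sum_{l=1}^N\Bigl(k_l-\frac12\Bigr),\qquad
B=\frac{n^{g-1}(n^2-1)}{12}-\sum_{l=1}^N e_l .$$
If $B>0$, then $s(A)\leq K/B$.
\end{lemma}

\begin{proof}
Write $f_l|\gamma=\sum_\sigma c^\gamma_{l\sigma}(\tau)\,\vartheta_{n,\sigma}$
and $F^\gamma=\det(c^\gamma_{l\sigma})$. Let $F$ be the determinant
corresponding to the identity. It is holomorphic on $\HH_g$, and
$F(\tau_0)\neq 0$. The number $K$ is an integer, and (\ref{tr2}) gives
$$(\det J)^{-K}F(\gamma\tau)=(\det U(\gamma))^{-1}F^\gamma(\tau).$$
Thus $F$ has a finite orbit under the action of weight $K$, and this orbit
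consists of constant multiples of the functions $F^\gamma$.

If $r\in\ZZ^g$ is congruent to $\sigma$, the coefficient of
$\exp(2\pi i\,r^Tz)$ in $f_l|\gamma$ is
$c^\gamma_{l\sigma}(\tau)\exp(\pi i\,r^T\tau r/n)$. Therefore
$$\ord_q c^\gamma_{l\sigma}\geq
n\,\phi_\gamma\Bigl(\frac{r_g}{n}\Bigr)-\frac{r_g^2}{2n}-e_l
=\frac n2\,y_\sigma(1-y_\sigma)-e_l,$$
where $y_\sigma$ is the fractional part of $r_g/n-(m'_\gamma)_g$. As $n$ is
even, $y_\sigma$ takes each of the values $0,\frac1n,\ldots,\frac{n-1}{n}$
exactly $n^{g-1}$ times. Expanding the determinant, we find
$$\ord_qF^\gamma\geq n^{g-1}\sum_{j=0}^{n-1}\frac{j(n-j)}{2n}-\sum_l e_l=B.$$

The $j$-th elementary symmetric function of the orbit of $F$ is a modular form
of weight $jK$ for the full group $\Sp(2g,\ZZ)$, of order at least $jB$ in
$q$. Since $F(\tau_0)\neq0$, one of these functions, with $j\geq 1$, does not
vanish at $\tau_0$.
\end{proof}

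\begin{proposition}\label{res}
Let $f_0,\ldots,f_g$ be Jacobi forms of defect at most $0$, of weights $k_j$
and indices $n_j$, which have no common zero on $A$. Then
$$s(A)\leq\frac{12}{g+1}\sum_{j=0}^g\frac{k_j}{n_j}.$$
\end{proposition}

\begin{proof}
After taking powers we may assume that all the indices are equal to $d$. Let
$\kappa$ be the average of the numbers $k_j/d$. The sections $f_j$ define a
finite surjective morphism $A\to\mathbf P^g$, so
$R=\bigoplus_{t\geq0}H^0(A,td\,\Theta)$ is a finite module over the polynomial
ring $P=\CC[f_0,\ldots,f_g]$. Choose homogeneous elements $p_1,\ldots,p_D$ of
positive degree which form a basis of $R$ over the fraction field of $P$. The
quotient of $R$ by $\bigoplus P\,p_l$ is a torsion module, so its part of
degree $t$ has dimension $O(t^{g-1})$. All implied constants in this proof are
independent of $t$.

For $n=td$ we thus obtain a basis of $R_n(\tau_0)$ consisting of all the
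products $f_0^{\beta_0}\cdots f_g^{\beta_g}p_l$ of degree $t$, together with
$O(n^{g-1})$ further elements. We lift the $p_l$, once and for all, and the
further elements by Lemma \ref{lift}.

Each product has defect $O(1)$. For fixed $l$ the exponents $\beta_j$ all have
the same average, so the average weight of the products is $\kappa n+O(1)$.
Each further element has weight $1$ and defect at most $n/8$. In the notation
of Lemma \ref{det} we get
$$K=\kappa\,n^{g+1}+O(n^g),\qquad B=\frac{n^{g+1}}{12}+O(n^g).$$
Letting $t\to\infty$ gives $s(A)\leq12\kappa$.
\end{proof}

\section{Covariants of the theta function}

We now construct the Jacobi forms to which Proposition \ref{res} will be
applied. Derivatives of $\theta$ are not themselves Jacobi forms. The unwanted
terms cancel in the product
$$\Psi_m(\tau,z;u):=\prod_{l=0}^3\theta[m](\tau,z+i^lu),\qquad u\in\CC^g,$$
because $\sum i^l=\sum i^{2l}=0$. We write $\Psi=\Psi_0$.

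A \emph{semi-invariant of degree $d$ and weight $p$} is a homogeneous
polynomial $I$ of degree $d>0$ in finitely many Taylor coefficients of a power
series $\psi(u)$, such that $I(\psi\circ h)=(\det h)^pI(\psi)$ for all
$h\in\GL_g(\CC)$.

\begin{lemma}\label{cov}
If $I$ is a semi-invariant of degree $d$ and weight $p$, then
$f_I(\tau,z):=I\bigl(\Psi(\tau,z;\cdot)\bigr)$ is a Jacobi form of weight
$2d+p$, index $4d$ and defect at most $0$.
\end{lemma}

\begin{proof}
Since $\sum i^l=0$, the function $\Psi(\tau,\cdot\,;u)$ lies in $R_4(\tau)$ for
every $u$. So do its Taylor coefficients in $u$, and hence
$f_I(\tau,\cdot)\in R_{4d}(\tau)$. Moreover
$\sum_l(z+i^lu)^TS(z+i^lu)=4z^TSz$, so (\ref{tr1}) gives
$$\Psi(\gamma\tau,J^{-T}z;u)=\pm(\det J)^2\exp(4\pi i\,z^TSz)\,
\Psi_{m_\gamma}(\tau,z;J^Tu).$$
In weight $2d+p$ and index $4d$ we therefore have
$f_I|\gamma=\pm I(\Psi_{m_\gamma})$. In particular the orbit of $f_I$ is
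finite.

The function $I(\Psi_{m_\gamma})$ is a linear combination of products of $4d$
partial derivatives of $\theta[m_\gamma]$ with respect to $z$. The monomials
$q^\nu\zeta^r$ of such a derivative have $r\in\ZZ+(m'_\gamma)_g$ and
$\nu=r^2/2=\phi_\gamma(r)$. The bound on the defect follows from the convexity
of $\phi_\gamma$.
\end{proof}

For the rest of the paper $\theta$ stands for $\theta(\tau_0,\cdot)$. Fix
$x\in\CC^g$ and put $\psi=\Psi(\tau_0,x;\cdot)$. For $h\in\GL_g(\CC)$ let
$\Sigma(h)\subset\ZZ_{\geq0}^g$ be the set of exponents of the monomials
occurring in $\psi\circ h$. We need to know that this set extends to infinity
in each coordinate direction.

\begin{lemma}\label{ray}
If $w\in\RR^g$ and the function $\beta\mapsto w\cdot\beta$ is bounded below on
$\Sigma(h)$, then all the entries of $w$ are nonnegative.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $w_1$. Write $u=(t,u')$, let $v$ be the first
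column of $h$, and expand
$$\theta(x+hu)=\sum_\beta a_\beta(t)\,u'^\beta .$$
Let $\beta$ be the first exponent, in the graded lexicographic order, for which
$a_\beta\not\equiv0$, and let $k$ be its degree. Up to sign, the coefficient of
$u'^{4\beta}$ in $\psi\circ h$ is the nonzero entire function
$P(t)=\prod_{l=0}^3a_\beta(i^lt)$. It suffices to show that $P$ is not a
polynomial.

The line $x+\CC v$ lies in the closed set $Z_k$ of points at which $\theta$ has
multiplicity at least $k$. Let $\partial$ be the constant coefficient operator
of order $k$ for which $a_\beta(t)=\partial\theta(x+tv)$, and put
$$N(z)=|\partial\theta(z)|\,\exp\bigl(-\pi\,(\operatorname{Im}z)^T
(\operatorname{Im}\tau_0)^{-1}(\operatorname{Im}z)\bigr).$$
By the Leibniz rule the restriction of $N$ to $Z_k$ is periodic, so it is a
continuous function on the image of $Z_k$ in $A$.

If $P$ were a polynomial, the function $G(t)=\prod_{l=0}^3N(x+i^ltv)$ would
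tend to $0$ as $t\to\infty$, because of the Gaussian factor. On the other hand
$A$ is a compact group, so there is a sequence of integers $n\to\infty$ along
which $nv$ and $niv$ both tend to $0$ in $A$. Choose $t_0$ with
$P(t_0)\neq0$. Along this sequence $G(t_0+n)\to G(t_0)\neq0$, a contradiction.
\end{proof}

\begin{proposition}\label{nonvan}
For every rational number $a>\alpha(x)$ there is a semi-invariant $I$, of some
degree $d$ and of weight $4ad$, such that $f_I(\tau_0,x)\neq0$.
\end{proposition}

\begin{proof}
We claim that for every $h$ the point $\mathbf a=(4a,\ldots,4a)$ lies in the
convex hull of $\Sigma(h)$. Otherwise there is a nonzero $w\in\RR^g$ with
$w\cdot\beta\geq4a\sum w_l$ for all $\beta\in\Sigma(h)$. By Lemma \ref{ray} the
entries of $w$ are nonnegative. Increasing them slightly and clearing
denominators, we get $w'\in\ZZ^g_{>0}$ with
$\ord_{w'}(\psi\circ h)>4\alpha(x)|w'|$. But $\ord_{w'}$ is a valuation which
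is unchanged by the substitution $u\mapsto iu$, so
$$\ord_{w'}(\psi\circ h)=4\ord_{w'}\theta(x+hu)\leq4\alpha(x)|w'|.$$
This proves the claim.

Let $\psi_D$ be the Taylor polynomial of $\psi$ of degree $D$. The set of $h$
for which $\mathbf a$ lies in the convex hull of the exponents of
$\psi_D\circ h$ is Zariski open. These sets increase with $D$, and by the claim
they cover $\GL_g(\CC)$. We can therefore fix a single $D$ which works for all
$h$.

Write $4a=p_0/d_0$ with $p_0,d_0$ positive integers, and let $W$ be the
representation of $\GL_g(\CC)$ on polynomials of degree at most $D$. Consider
$\psi_D^{\otimes d_0}$ as a vector in $W^{\otimes d_0}\otimes\det^{-p_0}$. For
every maximal torus, the convex hull of its weights contains $0$. By the
Hilbert--Mumford criterion some homogeneous invariant polynomial, of degree
$e>0$ say, does not vanish at this vector. Its composition with the map
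$\varphi\mapsto\varphi^{\otimes d_0}$ is a semi-invariant of degree $ed_0$ and
weight $ep_0$ which does not vanish at $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{newton}]
Choose rational numbers $a_j>\alpha_j(A)$ for $0\leq j\leq g$. We construct
Jacobi forms $f_g,f_{g-1},\ldots,f_0$ of defect at most $0$, such that the
ratio of weight to index of $f_j$ is $\frac12+a_j$, and such that the common
zero locus of $f_g,\ldots,f_j$ on $A$ has pure dimension $j-1$. For $j=0$ this
means that it is empty.

Suppose that $f_g,\ldots,f_{j+1}$ have been found. Each component of their
common zero locus, which is $A$ itself if $j=g$, has dimension $j$. It
therefore contains a point $x$ with $\alpha(x)<a_j$. Lemma \ref{cov} and
Proposition \ref{nonvan} give a Jacobi form of defect at most $0$ and ratio
$\frac12+a_j$ which does not vanish at $x$. We raise these finitely many forms
to a common index, and let $f_j$ be a general linear combination of them.

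Proposition \ref{res} now gives
$s(A)\leq\frac{12}{g+1}\sum_j(\frac12+a_j)$. It remains to let $a_j$ tend to
$\alpha_j(A)$.
\end{proof}

\section{The Newton distance on a simple abelian variety}

The Newton distance is large when $\Theta$ has high contact with a linear
subspace of small codimension. We show that on a simple abelian variety this
cannot happen all along a subvariety of large dimension, unless $\Theta$ is
very singular there.

\begin{proposition}\label{gauss}
Let $A$ be simple, let $Z\subset A$ be an irreducible subvariety of dimension
$j\geq1$, and let $\rho$ be the multiplicity of $\Theta$ at a general point of
$Z$. Then $\alpha(x)\leq2\rho/j$ for very general $x\in Z$.
\end{proposition}

\begin{proof}
For $w\in\ZZ^g_{>0}$ and an integer $n$, the pairs
$(x,h)\in Z\times\GL_g(\CC)$ with $\ord_w\theta(x+hu)\geq n$ form a closed
algebraic set. Indeed, the condition is the vanishing of finitely many
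derivatives of a local equation of $\Theta$ along invariant vector fields.
There are countably many such sets. It is thus enough to prove that
$n\leq2\rho|w|/j$ whenever one of them dominates $Z$.

In that case there are a small connected open subset $V$ of the smooth locus of
$Z$, which we lift to $\CC^g$, and a holomorphic map $h:V\to\GL_g(\CC)$, such
that $\ord_w\theta(x+h(x)u)\geq n$ for all $x\in V$. Put
$T=\operatorname{diag}(t^{w_1},\ldots,t^{w_g})$ and define
$$y:\CC\times V\times\CC^g\longrightarrow\CC^g,\qquad y(t,x,u)=x+h(x)\,T\,u .$$
For an entire function $f$, let $\val(f)$ be the order of vanishing of
$f\circ y$ along $t=0$. It is finite if $f\neq0$, and it is zero if $f$ does
not vanish identically on $V$. By construction $\val(\theta)\geq n$.

\smallskip
\noindent
\textbf{Claim:} For every nonconstant entire function $f$ and every $l$ we have
$$\val(\partial f/\partial z_l)\geq\val(f)-2|w|/j.$$

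\smallskip
\noindent
\emph{Proof of claim.}
Let $\kappa=\min_l\val(\partial f/\partial z_l)$. We may assume that
$\kappa<\val(f)$. The map
$$\eta:=t^{-\kappa}\,(df)\circ y:\ \CC\times V\times\CC^g\longrightarrow
(\CC^g)^\vee$$
is holomorphic and does not vanish identically on $t=0$. Fix $u$ such that
$\eta_0(x):=\eta(0,x,u)$ is not identically zero. Denoting by $d_x$ the
differential in the direction of $V$, we have
$$\eta\circ d_xy=t^{-\kappa}\,d_x(f\circ y).$$
At $t=0$ the right hand side vanishes, while $d_xy$ is the inclusion of $T_xZ$
in $\CC^g$. Hence $\eta_0(x)$ annihilates $T_xZ$.

We next show that $\eta_0$ has rank $j$ at a general point of $V$. If not, it
is equal to a constant covector $\omega\neq0$ along some holomorphic arc. The
smooth points of $Z$ at which $\omega$ annihilates the tangent space form an
algebraic set. This set has positive dimension, so it contains an irreducible
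curve. The invariant $1$-form $\omega$ vanishes on this curve, and therefore
also on the nonzero abelian subvariety generated by the differences of its
points. This contradicts the simplicity of $A$.

Thus some $j\times j$ minor of
$$d_x\eta=t^{-\kappa}\,\bigl((\Hess f)\circ y\bigr)\,d_xy$$
does not vanish identically on $t=0$. By the Cauchy--Binet formula, some
$j\times j$ minor of $(\Hess f)\circ y$ has order at most $j\kappa$ in $t$. On
the other hand the chain rule gives
$$(\Hess f)\circ y=h(x)^{-T}\,T^{-1}\,\Hess_u(f\circ y)\,T^{-1}\,h(x)^{-1}.$$
The entries of $\Hess_u(f\circ y)$ have order at least $\val(f)$, and the
minors of $T^{-1}$ have order at least $-|w|$. So every $j\times j$ minor of
$(\Hess f)\circ y$ has order at least $j\val(f)-2|w|$. We conclude that
$j\kappa\geq j\val(f)-2|w|$, which is the claim.

\smallskip
Some partial derivative of $\theta$ of order $\rho$ does not vanish identically
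on $V$. Applying the claim $\rho$ times, we get $0\geq n-2\rho|w|/j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
We have $\alpha_0(A)\leq1$ and $\alpha_g(A)=0$, and Proposition \ref{gauss}
gives $\alpha_j(A)\leq\min\{1,2\mu/j\}$ for $j\geq1$. If $2\mu\leq g$, then
$$\sum_{j=0}^g\alpha_j(A)\leq1+\int_0^g\min\Bigl\{1,\frac{2\mu}{t}\Bigr\}\,dt
=1+2\mu+2\mu\log\frac{g}{2\mu}\leq2\mu\Bigl(1+\log\frac g\mu\Bigr).$$
If $2\mu>g$, the sum is at most $g$, and the same bound holds because
$\mu\leq g$. The result follows from Theorem \ref{newton}.
\end{proof}

\begin{remark}\label{needed}
Let $A=E\times A'$, with $E$ an elliptic curve and $A'$ general. Then $\mu=2$,
but varying $E$ shows that $s(A)\geq12$. The Jacobian of a very general
hyperelliptic curve is simple and has $\mu=[(g+1)/2]$. It satisfies
$s(A)\geq8+4/g$, since the hyperelliptic locus is swept out by pencils with
$\delta_0/\lambda=8+4/g$ (cf.\ \cite{CH}). So neither simplicity nor small
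multiplicity is enough by itself to give slope $6+o(1)$.
\end{remark}

\section{Jacobians and curves on $K3$ surfaces}

On the Jacobian of a Petri general curve, points of high multiplicity have
small Newton distance. This complements Proposition \ref{gauss}.

\begin{lemma}\label{petri}
Let $C$ be a Brill--Noether--Petri general curve, and let $x$ be a point of
multiplicity $\rho\geq1$ on the theta divisor of $JC$. Then
$\alpha(x)\leq1/\rho$.
\end{lemma}

\begin{proof}
The point $x$ corresponds to a line bundle $L$ of degree $g-1$ with
$h^0(L)=\rho$. By the Riemann--Kempf theorem (cf.\ \cite{ACGH}, Chapter VI),
the leading form of $\theta$ at $x$ is, up to a scalar, $Q=\det(s_at_b)$. Here
$(s_a)$ and $(t_b)$ are bases of $H^0(L)$ and $H^0(K_C\otimes L^\vee)$. The
Petri condition says that the $\rho^2$ linear forms $s_at_b\in H^0(K_C)$ are
independent. Let $X$ be their span.

The stabilizer of $Q$ in $\SL(X)$ contains the image of
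$\SL_\rho\times\SL_\rho$, which acts irreducibly on $X$. It therefore lies in
no proper parabolic subgroup. By \cite{Ke}, Corollary 5.1, the orbit of $Q$ is
closed, and in particular $Q$ is semistable.

Now choose linear coordinates and weights $w_1\leq\cdots\leq w_g$. Take a basis
$y_1,\ldots,y_{\rho^2}$ of $X$ in echelon form. The numbers $w'_l=\ord_wy_l$
are the weights of distinct coordinates, so $\sum w'_l\leq|w|$. The initial
forms of the $y_l$ are linearly independent, so $\ord_w$ restricts on
$\CC[y_1,\ldots,y_{\rho^2}]$ to the monomial valuation with weights $w'_l$. By
semistability $Q$ contains a monomial in the $y_l$ whose weight is at most
$\rho$ times the average of the $w'_l$. Hence the order of $\theta$ at $x$ with
respect to $w$ is at most
$\ord_wQ\leq\rho\,|w|/\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jac}]
(a) Let $Z\subset JC$ be irreducible of dimension $j\geq1$, and let $x\in Z$ be
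very general. If $x\notin\Theta$, then $\alpha(x)=0$. Otherwise Proposition
\ref{gauss} and Lemma \ref{petri} give
$$\alpha(x)\leq\min\{2\rho/j,\,1/\rho\}\leq\sqrt{2/j}.$$
Using the bound $\alpha_j\leq1$ for $j\leq2$, we obtain
$$\sum_{j=0}^g\alpha_j(JC)\leq3+\int_2^g\sqrt{2/t}\;dt=2\sqrt{2g}-1.$$
Since $24\sqrt2<34$, Theorem \ref{newton} gives $s(JC)<6+34/\sqrt g$. A very
general curve of genus $g$ satisfies both hypotheses, whence the last
assertion.

\noindent
(b) The curve $C$ is Brill--Noether--Petri general by \cite{L}, and its
Jacobian is simple by \cite{CvdG}. So the upper bound follows from (a). For the
lower bound we argue as in \cite{FP}, Proposition 2.2. The curve $C$ belongs to
a Lefschetz pencil, on which $\lambda$ has degree $g+1$ and $\delta_0$ has
degree $6g+18$. A cusp form of weight $k$ and order $b$ which does not vanish
at $JC$ gives a nonzero section of $k\lambda-b\delta_0$ over this pencil. Hence
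$k(g+1)\geq b(6g+18)$.
\end{proof}

\section{Further applications}

\subsection*{\bf Pluricanonical forms on $\mm_g$.}
Recall from \cite{HMu} that
$$K_{\mm_g}\equiv13\lambda-2\delta_0-3\delta_1-2\sum_{i\geq2}\delta_i,$$
and that for $g\geq4$ the sections of its multiples extend to any
desingularization. Theorem \ref{jac} controls the vanishing along $\delta_0$.
For the other boundary divisors we use theta constants and the inequalities of
Farkas and Popa.

\begin{proof}[Proof of Corollary \ref{pluri}]
Since $g>136^2$, Theorem \ref{jac} gives a cusp form $F$ of slope less than
$25/4$ which does not vanish identically on $\cM_g$. Let $\chi$ be the product
of the even theta constants. It does not vanish at the Jacobian of a Petri
general curve. It has weight $2^{g-2}(2^g+1)$ and order $2^{2g-5}$ in $q$.
Along $\delta_i$, for $i\geq1$, it vanishes to order at least
$2^{g-2}(2^i-1)(2^{g-i}-1)$, this being the number of characteristics which are
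odd on both components.

Let $G$ be a product of powers of $F$ and $\chi$, of total weight $a$, in which
$\chi$ accounts for one sixth of the weight. The closure of its divisor on
$\cM_g$ has class $a\lambda-\sum b_i\delta_i$, where $b_i$ is the order of $G$
along $\delta_i$. We have
$$\frac{b_0}{a}>\frac56\cdot\frac4{25}+\frac16\cdot\frac1{8.01}>\frac2{13},
\qquad
\frac{b_i}{a}>\frac{0.93}{6}>\frac2{13}\quad\text{for }4\leq i\leq[g/2].$$
For the remaining coefficients, \cite{FP}, Theorem 1.1, gives
$$b_1\geq12b_0-a>\frac{11a}{13},\qquad
b_i\geq(6i+18)b_0-(i+1)a>\frac{(23-i)a}{13}\quad\text{for }i=2,3.$$

We can therefore choose a rational number $\beta>a/13$ with $3\beta\leq b_1$
and $2\beta\leq b_i$ for all $i\neq1$. Let $l$ be large and divisible. For
every Siegel modular form $H$ of weight $l(13\beta-a)$, the product $G^lH$
restricts to a section of $l\beta K_{\mm_g}$. The forms $H$ embed $\cA_g$ in
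projective space, so by the Torelli theorem these sections define a birational
map.
\end{proof}

\subsection*{\bf A slope inequality for families of abelian varieties.}
Let $\cA'_g$ be Mumford's partial compactification of $\cA_g$ by degenerations
of toric rank one, and let $\delta$ be its boundary class.

\begin{corollary}
Let $B\subset\cA'_g$ be a complete irreducible curve passing through a simple
abelian variety whose theta divisor has maximal multiplicity $\mu$. Then
$$B\cdot\delta\leq
\Bigl(6+24\,\frac\mu g\Bigl(1+\log\frac g\mu\Bigr)\Bigr)\,B\cdot\lambda .$$
\end{corollary}

\begin{proof}
The closure in $\cA'_g$ of the divisor of a cusp form of weight $k$ and order
$b$ has class $k\lambda-b\delta$ (cf.\ \cite{M}). If the form does not vanish
at the given point, this class has nonnegative degree on $B$. Now apply Theorem
\ref{simple}.
\end{proof}

By Theorem \ref{jac} and its proof, the Jacobians of a very general Lefschetz
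pencil on a $K3$ surface of Picard number one, in the primitive class, include
simple members with $\mu\leq\sqrt g$. For these pencils
$B\cdot\delta=\bigl(6+\frac{12}{g+1}\bigr)B\cdot\lambda$, so the constant $6$
cannot be lowered here either.

\end{document}
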